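\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\avb}[1]{\langle #1\rangle_{\partial}}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Canonical K\"ahler metrics on conjugate varieties]{On constant scalar curvature K\"ahler metrics on conjugate varieties}
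\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the existence of a constant scalar curvature K\"ahler metric on a projective manifold is not an algebraic property. In each dimension at least nine, we construct a variety over a number field which carries such a metric, while one of its Galois conjugates has no extremal metric in any K\"ahler class.
\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Aubin and Yau \cite{Aub78}, \cite{Yau78} and the solution of the Yau--Tian--Donaldson conjecture for Fano manifolds \cite{CDS15}, \cite{Tia15}, algebraic geometry decides whether a projective manifold $X$ has a K\"ahler--Einstein metric. In particular the answer is the same for $X$ and for its conjugate $X^\sigma$, obtained by applying a field automorphism $\sigma\in\Aut(\C)$ to the defining equations. More recently, Boucksom--Jonsson \cite{BJ25} and Darvas--Zhang \cite{DZ25} gave algebraic criteria for the existence of a constant scalar curvature K\"ahler (cscK) metric in the class of a given ample line bundle.

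Calabi's problem \cite{Cal82}, however, concerns all K\"ahler classes, and its most basic form asks which manifolds carry a cscK or extremal metric at all. For projective manifolds, is this again decided by algebraic geometry? The polarized criteria do not tell, since $\sigma$ does not act on transcendental K\"ahler classes, and to our knowledge the question has remained open. We answer it in the negative.

Throughout, $\zeta=e^{2\pi\sqrt{-1}/5}$, and $\sigma$ is any automorphism of $\C$ with $\sigma(\zeta)=\zeta^2$.

\begin{Thm}\label{main}
For every $n\geq 9$ there is a smooth complex projective $n$-fold $X$, defined over a number field and with no nonzero holomorphic vector field, such that $X$ admits a cscK metric and $X^\sigma$ admits no extremal K\"ahler metric in any K\"ahler class.
\end{Thm}

The manifolds $X$ and $X^\sigma$ are isomorphic as abstract schemes. Hence no property of the underlying scheme characterizes the projective manifolds which have a cscK metric, or those which have an extremal metric. K-stability was extended to arbitrary K\"ahler classes by Dervan--Ross \cite{DR17} and Sj\"ostr\"om Dyrefelt \cite{SD18}, and in their language the proof gives the following.

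\begin{Thm}[Stability version]\label{mainK}
The manifold $X$ is K-semistable in some K\"ahler class. In every K\"ahler class, $X^\sigma$ is K-unstable and its Mabuchi functional is unbounded below.
\end{Thm}

Our examples are projective bundles. We write $\PP(E)$ for the bundle of one-dimensional quotients of $E$. An extension of vector bundles
\begin{equation}\label{ext}
0\to E'\to E\to E''\to 0
\end{equation}
on a manifold $B$ defines a test configuration $\cX=\PP(\mathcal E)\to\PP^1$ of $X=\PP(E)$. Here $\mathcal E$ is the bundle on $B\times\PP^1$ obtained by pushing out \eqref{ext} along $E'\boxtimes\cO\to E'\boxtimes\cO([0])$. The central fibre is $X_0=\PP(E'\oplus E'')$. It carries the vector field $\xi$ which scales $E'$, and we regard the Futaki invariant $\Fut(\xi,\cdot)$ as a function on its K\"ahler cone. Both theorems above will be deduced from the next one.

\begin{Thm}\label{tech}
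For every $n\geq 9$ there are a smooth projective variety $B$ of dimension $n-3$ and an extension \eqref{ext} of bundles of rank two, all defined over $\overline{\Q}$, with the following properties.
\begin{enumerate}
\item[(i)] $H^0(X,T_X)=0$ and $H^0(X_0,T_{X_0})=\C\xi$.
\item[(ii)] $X_0$ has a cscK metric, at whose class the differential of $\Fut(\xi,\cdot)$ is nonzero.
\item[(iii)] Every K\"ahler class of $X^\sigma$ extends to a class on $\cX^\sigma$ which is K\"ahler on all fibres and has negative Donaldson--Futaki invariant.
\end{enumerate}
\end{Thm}

Conjugate varieties with different topology go back to Serre \cite{Ser64}. The closest precedent for our use of complex multiplication is the work of Charles \cite{Cha09}, who distinguished the real cohomology algebras of conjugate varieties through the change of a CM type. Obstructing extremal metrics on $\PP(E)$ by a subbundle is an idea of Burns--de Bartolomeis \cite{BdB88}, developed by Ross--Thomas \cite{RT06}. The role of higher Chern classes when the slopes agree is studied in \cite{KR14}, \cite{OS24}. Our metrics on $X_0$ come from a variant of the generalized Calabi ansatz of \cite{ACGT11}. The new point is that the transcendental part of a K\"ahler class can contribute to the Futaki invariant with a sign which depends on the CM type.

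\section{Proofs}

We first recall the two general results which we use.

\begin{Thm}[{\cite{DR17}, \cite{SD18}, with \cite{BB17}}]\label{semistable}
Let $M$ be a compact complex $n$-fold with a K\"ahler class $a$. Let $\mathcal M\to\PP^1$ be a $\C^*$-equivariant proper holomorphic submersion, equivariantly trivial with fibre $M$ over $\PP^1\setminus\{0\}$. Let $\cA\in H^{1,1}(\mathcal M,\R)$ be K\"ahler on every fibre and equal to $a$ on $M$. Put
\[
\DF(\mathcal M,\cA)=K_{\mathcal M/\PP^1}\cdot\cA^n+\frac{n}{n+1}\,\frac{c_1(M)\cdot a^{n-1}}{a^n}\,\cA^{n+1}.
\]
If $a$ contains a cscK metric, then the Mabuchi functional of $a$ is bounded below. If it is bounded below, then $(M,a)$ is K-semistable, and in particular $\DF(\mathcal M,\cA)\geq0$.
\end{Thm}

\noindent
The references ask that $\cA$ be relatively K\"ahler. This follows from our hypothesis by patching fibrewise potentials with a partition of unity on $\PP^1$.

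\begin{Thm}[{LeBrun--Simanca \cite{LS94}}]\label{LS}
Let $(M,\omega)$ be a compact cscK manifold. Assume that, for every nonzero holomorphic vector field $v$ which has a zero, the differential of $\Fut(v,\cdot)$ at $[\omega]$ is nonzero. Then every sufficiently small deformation of $M$ admits a cscK metric.
\end{Thm}

\begin{proof}[Proof of Theorem \ref{tech}]
The first two steps concern only the fibre $\PP^3$ and its moment simplex.

\medskip
\noindent\emph{Step 1. A computation on the simplex.}
Let $\Delta=\{x\in\R^4_{\geq0}\mid\sum x_i=1\}$, with the measure $dx=dx_1dx_2dx_3$. Let $d\nu$ be the measure on $\partial\Delta$ which, on each facet, is Lebesgue measure in two of the three remaining coordinates. We write $\av{f}$ and $\avb{f}$ for the mean values of $f$ over $\Delta$ and $\partial\Delta$. We use the affine coordinates
\begin{align*}
z_0&=-x_1-x_2+x_3+x_4,\\
z_1&=x_1-x_2-x_3+x_4,\\
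z_2&=x_1-x_2+x_3-x_4.
\end{align*}
The double transpositions of the $x_i$ change the signs of two of the $z_j$. So both means of a monomial in $z_0,z_1,z_2$ vanish unless its three exponents have the same parity. Dirichlet's formula $\int_\Delta x^k\,dx=k!/(|k|+3)!$ and its analogue on the facets give, for $j\neq k$,
\begin{equation}\label{moments}
\begin{array}{c|ccc}
f& z_j^2 & z_0z_1z_2 & z_j^2z_k^2\\ \hline
\av{f} & 1/5 & -1/15 & 1/21\\
\avb{f} & 1/3 & -2/15 & 1/9
\end{array}
\end{equation}
For a polynomial $p$ on $\Delta$ we set
\[
\Phi(p)=\avb{z_0p}\av{p}-\avb{p}\av{z_0p}.
\]

Let $s=\pm1$ and $0<\epsilon<1/10$. We say that a pair of vectors $u,w\in\R^2$ has \emph{type $(s,\epsilon)$} if
\begin{equation}\label{type}
|u_1|,\ |u_2-1|,\ |w_1-s|,\ |w_2|\ \leq\ \epsilon^2.
\end{equation}
Given such a pair and a Hermitian $2\times2$ matrix $P$, put $Z=z_1\diag(w)+z_2\diag(u)$ and
\begin{equation}\label{weight}
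p_P=\det\bigl(I+P(\epsilon z_0I+Z)\bigr)\,\det\bigl(I+P(\epsilon z_0I-Z)\bigr).
\end{equation}

\begin{Lem}\label{sign}
Fix $0<\lambda\leq1/4$. The following hold for all sufficiently small $\epsilon>0$ and all pairs $(u,w)$ of type $(s,\epsilon)$.
\begin{enumerate}
\item[(a)] If $s=1$, then $\Phi(p_P)>0$ whenever $0<P<I$.
\item[(b)] If $s=-1$ and $P(\kappa)=\left(\begin{smallmatrix}\lambda&\sqrt\kappa\\ \sqrt\kappa&\lambda\end{smallmatrix}\right)$, then $\kappa\mapsto\Phi(p_{P(\kappa)})$ has a simple zero in $(0,\lambda^2/2)$.
\end{enumerate}
\end{Lem}

\begin{proof}[Proof of Lemma \ref{sign}]
Let $0<P<I$, with diagonal entries $P_1,P_2$, and put
\[
\kappa=|P_{12}|^2,\qquad \delta=\det P=P_1P_2-\kappa,\qquad \Sigma=P_1^2+P_2^2.
\]
Then $P_1,P_2,\kappa,\delta\in[0,1]$ and $\kappa\leq\tr P$. We have
\[
\det(I+P\diag(d_1,d_2))=1+P_1d_1+P_2d_2+\delta d_1d_2.
\]
Hence $\Phi=\Phi(p_P)$ is a polynomial in $P_1,P_2,\kappa,\epsilon$ and the four errors $u_1$, $u_2-1$, $w_1-s$, $w_2$. It vanishes identically for $P_1=P_2=\kappa=0$, so each of its monomials contains one of these three variables. Therefore
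\begin{equation}\label{taylor}
|\Phi-\Phi_0-\epsilon\Phi_1|\leq C\epsilon^2\tr P.
\end{equation}
Here $\Phi_0$ and $\Phi_1$ are the values of $\Phi$ and $\partial_\epsilon\Phi$ when $\epsilon$ and the errors are set to zero, and $C$ denotes an absolute constant.

When $\epsilon$ and the errors are zero,
\[
p_P=1-P_1^2z_1^2-P_2^2z_2^2-2s\kappa z_1z_2+\delta^2z_1^2z_2^2.
\]
By \eqref{moments}, its two means are
\[
m=1-\frac{\Sigma}{5}+\frac{\delta^2}{21},\qquad m_\partial=1-\frac{\Sigma}{3}+\frac{\delta^2}{9},
\]
while $\av{z_0p_P}=2s\kappa/15$ and $\avb{z_0p_P}=4s\kappa/15$. Thus
\begin{equation}\label{Phi0}
\Phi_0=\frac{2s\kappa}{15}\Bigl(1-\frac{\Sigma}{15}-\frac{\delta^2}{63}\Bigr),\qquad\text{and so}\qquad s\Phi_0\geq\frac{\kappa}{10}.
\end{equation}

Next we evaluate $\Phi_1$ at $\kappa=0$. When $\kappa$ and the errors are zero,
\[
p_P=\prod_{j=1,2}\bigl((1+\epsilon P_jz_0)^2-P_j^2z_j^2\bigr).
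\]
Its $\epsilon$-derivative at $\epsilon=0$ is $2z_0\sum P_j(1-P_k^2z_k^2)$, where the sum runs over $(j,k)=(1,2),(2,1)$. It follows that
\[
\Phi_1|_{\kappa=0}=2\sum P_j\Bigl[m\Bigl(\frac13-\frac{P_k^2}{9}\Bigr)-m_\partial\Bigl(\frac15-\frac{P_k^2}{21}\Bigr)\Bigr].
\]
We have $m\geq3/5$, and $m_\partial\leq m$ because $\delta^2\leq\Sigma/2$. So each bracket is at least $\frac35(\frac{2}{15}-\frac{4}{63})=\frac{22}{525}>\frac1{24}$. As $\Phi_1$ is a polynomial in $P_1,P_2,\kappa$, we get in general
\begin{equation}\label{Phi1}
\Phi_1\geq\tfrac1{12}\tr P-C\kappa.
\end{equation}

For $s=1$, the estimates \eqref{taylor}, \eqref{Phi0} and \eqref{Phi1} give
\[
\Phi\geq\bigl(\tfrac1{10}-C\epsilon\bigr)\kappa+\epsilon\bigl(\tfrac1{12}-C\epsilon\bigr)\tr P,
\]
which proves (a).

Let $s=-1$ and $P=P(\kappa)$ with $0\leq\kappa\leq\lambda^2/2$. The factor in parentheses in \eqref{Phi0} increases with $\kappa$, so $\partial_\kappa\Phi_0\leq-1/10$. As $\epsilon\to0$, the function $\Phi$ tends to $\Phi_0$ in $C^1([0,\lambda^2/2])$, uniformly in $(u,w)$. So for small $\epsilon$ we have $\partial_\kappa\Phi<0$ on the whole interval, and $\Phi<0$ at $\kappa=\lambda^2/2$. At $\kappa=0$, \eqref{taylor} and \eqref{Phi1} give $\Phi\geq2\lambda\epsilon(\frac1{12}-C\epsilon)>0$. This proves (b).
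\end{proof}

\noindent\emph{Step 2. A weighted equation on $\PP^3$.}
Let $\omega_\psi=\omega_{FS}+\ddb\psi\in2\pi c_1(\cO(1))$ be a K\"ahler form on $\PP^3$, with $\psi$ invariant under the compact diagonal torus. On the open orbit, put $\tau_j=\log|W_j/W_4|^2$ for $j=1,2,3$. Then $\omega_\psi=\ddb\varphi(\tau)$, where $\varphi=\log(1+\sum e^{\tau_j})+\psi$. The moment map onto $\Delta$ is given by $x_j=\partial\varphi/\partial\tau_j$. We view the Hessian $\varphi_{jk}=\partial^2\varphi/\partial\tau_j\partial\tau_k$ as a function on $\Delta$, and write $\partial_j=\partial/\partial x_j$ for $j=1,2,3$. For a polynomial $p$ which is positive on $\Delta$, define
\[
S_p(\psi)=-\frac1p\sum_{j,k}\partial_j\partial_k(p\,\varphi_{jk}).
\]
By Abreu's formula \cite{Abr98}, $S_1(\psi)$ is the scalar curvature $\tr_{\omega_\psi}\mathrm{Ric}(\omega_\psi)$.

The functions $\varphi_{jk}$ are smooth up to $\partial\Delta$. Along $x_1=0$ they satisfy $\varphi_{1k}=0$ and $\partial_1\varphi_{11}=1$, and symmetrically along the other facets. Integrating by parts twice as in \cite{Don02}, we obtain
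\begin{equation}\label{parts}
\int_\Delta f\,S_p(\psi)\,p\,dx=\int_{\partial\Delta}f\,p\,d\nu\qquad\text{for every affine function } f.
\end{equation}

Let $\iota$ be the permutation $(12)(34)$, acting on $\PP^3$ and on $\Delta$. It fixes $z_0$ and negates $z_1$ and $z_2$. In particular it fixes each $p_P$.

\begin{Lem}\label{ift}
In the space of $\iota$-invariant polynomials of degree at most four, the constant $1$ has a neighbourhood $\mathcal U$ with the following property. For each $p\in\mathcal U$ there is a smooth $\iota$-invariant $\psi$ as above such that $S_p(\psi)=b_0+b_1z_0$ for some constants $b_0,b_1$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{ift}]
We have $\varphi_{jk}=(\partial x_j,\partial x_k)_{\omega_\psi}$ and $\sum_k\partial_k\varphi_{jk}=\tr_{\omega_\psi}\ddb x_j$. Hence
\[
S_p(\psi)=S_1(\psi)-\frac2p\sum_j(\partial_jp)\tr_{\omega_\psi}\ddb x_j-\frac1p\sum_{j,k}(\partial_j\partial_kp)(\partial x_j,\partial x_k)_{\omega_\psi}.
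\]
Each $x_j$ differs from its Fubini--Study value by the derivative of $\psi$ along a fixed smooth vector field. So
\[
(\psi,b_0,b_1,p)\longmapsto S_p(\psi)-b_0-b_1z_0
\]
is a smooth map near $(0,S_1(0),0,1)$, where $\psi\in C^{4,1/2}(\PP^3)$, the target is $C^{0,1/2}(\PP^3)$, and all functions are invariant under the torus and $\iota$.

Its derivative there in the first three variables is $-\mathcal D^*\mathcal D\dot\psi-\dot b_0-\dot b_1z_0$, where $\mathcal D^*\mathcal D$ is the Lichnerowicz operator of $\omega_{FS}$. This operator is elliptic and self-adjoint. The torus invariant functions in its kernel are the affine functions of $x$, and the $\iota$-invariant ones among them are spanned by $1$ and $z_0$. The derivative is therefore an isomorphism once $\dot\psi$ is required to be orthogonal to $1$ and $z_0$. We conclude by the implicit function theorem and elliptic regularity.
\end{proof}

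We now fix the constants. First choose $\lambda\leq1/4$ so small that $p_{P(\kappa)}\in\mathcal U$ for all $\kappa\in[0,\lambda^2/2]$, all $\epsilon<1/10$ and all $(u,w)$ satisfying \eqref{type}. Then choose a rational $\epsilon$ for which Lemma \ref{sign} holds.

\medskip
\noindent\emph{Step 3. The construction.}
Let $J$ be the Jacobian of the curve $y^2=x^5+1$, with its principal polarization. The automorphism $x\mapsto\zeta x$ embeds $K=\Q(\zeta)$ in $\End(J)_\Q$, and the Rosati involution restricts to complex conjugation on $K$. The forms $dx/y$ and $x\,dx/y$ have eigenvalues $\zeta$ and $\zeta^2$. So $c\in K$ acts on $T_0J$ as $\diag(c,\sigma c)$ in a suitable orthonormal basis.

Let $K^-=\{c\in K\mid\bar c=-c\}$. For $c\in K^-$ write $(c,\sigma c)=\sqrt{-1}\,(c_1,c_2)$. The vectors $(c_1,c_2)$ are dense in $\R^2$. On $T_0J^\sigma$, the conjugate of the endomorphism $c$ has eigenvalues $\sigma^2c=\bar c$ and $\sigma c$. In other words,
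\begin{equation}\label{flip}
\text{passing from $J$ to $J^\sigma$ replaces $(c_1,c_2)$ by $(-c_1,c_2)$.}
\end{equation}
Choose $u,w\in K^-$ whose vectors form a pair of type $(-1,\epsilon)$. By \eqref{flip}, they form a pair of type $(1,\epsilon)$ on $J^\sigma$.

Let $A=J\times J$, with the product principal polarization $\Theta$. The matrices
\[
R=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad R'=\begin{pmatrix}1&0\\0&-1\end{pmatrix}
\]
generate a dihedral group $\Gamma$ of order eight acting on $(A,\Theta)$. By means of $\Theta$ we identify $H^{1,1}(A,\R)$ with the Hermitian endomorphisms of $T_0A=\C^2\otimes T_0J$. The K\"ahler classes are the positive definite ones, and the top self-intersection is $4!\det$. The subspace $\NS(A)_\Q$ consists of the Rosati-symmetric elements of $\End(A)_\Q$, see \cite[Section 5.2]{BL04}. On this subspace the identification is algebraic, so it commutes with $\sigma$.

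For $c\in K^-$ the endomorphism $R\otimes c$ is symmetric, and we denote its class by $\ell(c)\in\NS(A)_\Q$. It is fixed by $R$ and negated by $R'$. By Schur's lemma, the $\Gamma$-invariant classes in $H^{1,1}(A,\R)$ are the $I\otimes H$ with $H$ a Hermitian $2\times2$ matrix. With respect to the two eigenspaces of $R$ we have
\begin{equation}\label{blocks}
I\otimes H+\ell(c)=\bigl(H+\diag(c_1,c_2)\bigr)\oplus\bigl(H-\diag(c_1,c_2)\bigr).
\end{equation}

For a sufficiently divisible integer $N>0$ there are $\langle R\rangle$-linearized line bundles $L_1,L_3$ on $A$, defined over $\overline\Q$, with
\[
c_1(L_1)=N\bigl(-\epsilon\Theta+\ell(u+w)\bigr),\qquad c_1(L_3)=N\bigl(\epsilon\Theta+\ell(u-w)\bigr).
\]
To find them, represent a multiple of each class by a line bundle and take the tensor product of its pull-backs under $\langle R\rangle$. Put $L_2=R'^*L_1$ and $L_4=R'^*L_3$. Up to sign and the factor $2N$, the differences $c_1(L_i)-c_1(L_j)$ with $i\neq j$ are
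\[
\ell(u\pm w),\qquad \epsilon\Theta\pm\ell(u),\qquad \epsilon\Theta\pm\ell(w).
\]
All of them are indefinite by \eqref{type} and \eqref{blocks}. Hence
\begin{equation}\label{nohom}
\Hom(L_i,L_j)=0\qquad(i\neq j).
\end{equation}
The class of $L_3\otimes L_1^{-1}$ has eigenvalues $2N(\epsilon\pm w_1)$ and $2N(\epsilon\pm w_2)$. Exactly one of them is negative and none is zero. So $H^1(A,L_3\otimes L_1^{-1})\neq0$ by the index theorem \cite[Section 16]{Mum70}. After twisting the linearization of $L_3$ by a character of the cyclic group $\langle R\rangle$, we may assume that
\begin{equation}\label{H1}
H^1(A,L_3\otimes L_1^{-1})^{\langle R\rangle}\neq0.
\end{equation}

By the Godeaux--Serre construction \cite[Proposition 15]{Ser58}, there is a smooth complete intersection $Y$ over $\overline\Q$, of dimension $d=n-7\geq2$, on which $\Gamma$ acts freely. Taking the degrees large, we may assume that $K_Y$ is ample. Both $Y$ and $Y^\sigma$ have $b_1=0$. Put
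\[
B=(A\times Y)/\Gamma,\qquad B'=(A\times Y)/\langle R\rangle,
\]
and let $q\colon B'\to B$ be the natural \'etale double cover. The bundles $L_1,L_3$ descend to line bundles $M_1,M_3$ on $B'$. Define
\[
E''=q_*M_1,\qquad E'=q_*M_3.
\]
Their pull-backs to $A\times Y$ are $L_1\oplus L_2$ and $L_3\oplus L_4$. The group $\Ext^1(E'',E')=\Ext^1(q^*q_*M_1,M_3)$ has $H^1(B',M_3\otimes M_1^{-1})$ as a direct summand, and this is nonzero by \eqref{H1}. We let \eqref{ext} be any non-split extension defined over $\overline\Q$.

We record how this construction produces the polynomials of Step 1. Let $H$ be positive definite, and put $\alpha=N(I\otimes H)$ and $\alpha_i=\alpha+c_1(L_i)$. For $x\in\Delta$ we have
\[
\sum x_i\alpha_i=N\bigl(I\otimes H+\epsilon z_0\Theta+z_1\ell(w)+z_2\ell(u)\bigr).
\]
So \eqref{blocks} gives
\begin{equation}\label{volume}
\Bigl(\sum x_i\alpha_i\Bigr)^4=4!\,N^4(\det H)^2\,p_P(x),\qquad P=H^{-1}.
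\end{equation}
This holds on $A$ with a pair of type $(-1,\epsilon)$, and on $A^\sigma$ with a pair of type $(1,\epsilon)$.

\medskip
\noindent\emph{Step 4. Proof of (i).}
We have $H^0(B,T_B)=0$, because $R^2$ acts on $A$ as $-1$ and $K_Y$ is ample. So the vector fields of a projective bundle over $B$ are the endomorphisms of the underlying vector bundle modulo scalars.

By \eqref{nohom}, and since $R'$ interchanges the two summands upstairs, we have $\End E'=\End E''=\C$ and $\Hom(E',E'')=\Hom(E'',E')=0$. This gives the assertion for $X_0$. An endomorphism of $E$ preserves $E'$ and is a scalar on it. After subtracting that scalar, it factors through a map $E''\to E$. The composite $E''\to E\to E''$ is a scalar, which is zero since \eqref{ext} does not split. So the map lies in $\Hom(E'',E')=0$. Thus $\End E=\C$, and (i) follows.

\medskip
\noindent\emph{Step 5. Proof of (ii).}
Let $V=\PP(L_1\oplus\dots\oplus L_4)\to A$, so that $X_0=(V\times Y)/\Gamma$. We write $h=c_1(\cO(1))$ on every projective bundle. The next lemma holds, with the same proof, for the conjugate data.

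\begin{Lem}\label{ansatz}
Assume that $H$ and $\alpha_1,\dots,\alpha_4$ are positive definite, and let $P=H^{-1}$. Then each $\iota$-invariant $\psi$ as in Step 2 defines a $\Gamma$-invariant K\"ahler form $\omega\in2\pi(h+\alpha)$ on $V$, whose scalar curvature is $S_{p_P}(\psi)$. The moment map $x$ of the fibrewise torus action pushes $\omega^7$ forward to a positive multiple of $p_P\,dx$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{ansatz}]
Give $L_1$ and $L_3$ Hermitian metrics with translation invariant curvature. These are unique up to scale, hence $R$-invariant. Transport them to $L_2$ and $L_4$ by $R'$. Then $\Gamma$ acts unitarily on $\bigoplus L_i$ and permutes the summands through $\iota$. Using unitary frames of the $L_i$, we may regard $\psi$ as a $\Gamma$-invariant function on $V$. Let $\omega$ be the sum of the curvature form of $\cO(1)$, the translation invariant form in $2\pi\alpha$, and $\ddb\psi$.

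Choose local holomorphic frames of the $L_i$, with squared norms $e^{-\rho_i}$. Let $W_i$ be the corresponding homogeneous coordinates, and put $\tau_j=\log|W_j/W_4|^2+\rho_j-\rho_4$. If $\omega_i$ is the translation invariant form in $2\pi\alpha_i$, then on the open orbits
\[
\omega=\sum_{i=1}^4x_i\omega_i+\sum_{j,k=1}^3\varphi_{jk}\sqrt{-1}\,\partial\tau_j\wedge\bar\partial\tau_k.
\]
Thus, for the splitting of $T_V$ given by the Chern connection, $\omega$ is the orthogonal sum of $\sum x_i\omega_i$ and $\omega_\psi$. This holds on all of $V$ by continuity, so $\omega$ is K\"ahler.

Write $p=p_P$. By \eqref{volume}, $\omega^7$ is a constant times $p(x)\det(\varphi_{jk})$ times the squared modulus of the local holomorphic volume form $\Omega_A\wedge\bigwedge_j d\log(W_j/W_4)$, where $\Omega_A$ trivializes $K_A$. This gives the last assertion, and shows that $\mathrm{Ric}(\omega)=-\ddb\log(p\det(\varphi_{jk}))$.

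We have $\tr_{\sum x_i\omega_i}(\omega_j-\omega_4)=\partial_j\log p$ and $\partial/\partial\tau_j=\sum_k\varphi_{jk}\partial_k$. Hence, for a function $f$ of $\tau$,
\[
\tr_\omega\ddb f=\frac1p\sum_{j,k}\partial_j(p\,\varphi_{jk}\,\partial_kf).
\]
We apply this to $f=-\log(p\det(\varphi_{jk}))$. Since $\sum_k\varphi_{jk}\partial_k\log\det(\varphi_{lm})=\sum_k\partial_k\varphi_{jk}$, the result is $S_p(\psi)$.
\end{proof}

The product of such a metric with a $\Gamma$-invariant K\"ahler metric of $Y$ descends to $X_0$. We normalize $\xi$ so that its Hamiltonian is $z_0$. Then $\Fut(\xi,\cdot)$ is the integral of $z_0(S-\bar S)$, where $S$ is the scalar curvature and $\bar S$ its mean. The scalar curvature of $Y$ does not contribute to this integral. By Lemma \ref{ansatz} and \eqref{parts}, the Futaki invariant is therefore a positive smooth function of the class times
\begin{equation}\label{fut}
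\int_{\partial\Delta}z_0p_P\,d\nu-\frac{\int_{\partial\Delta}p_P\,d\nu}{\int_\Delta p_P\,dx}\int_\Delta z_0p_P\,dx=\frac{2\,\Phi(p_P)}{\av{p_P}}.
\end{equation}

Now give $Y$ its K\"ahler--Einstein metric, which is $\Gamma$-invariant by uniqueness. Take $H=P(\kappa)^{-1}$ with $0<\kappa<\lambda^2/2$. Then $H>2I$, so all the $\alpha_i$ are positive definite. We obtain a smooth path of K\"ahler classes on $X_0$. By Lemma \ref{sign}(b) and \eqref{fut}, the Futaki invariant has a simple zero on this path.

At that zero, choose $\psi$ by Lemma \ref{ift}. The scalar curvature of the resulting metric on $X_0$ is a constant plus $b_1z_0$. Its Futaki invariant is a positive multiple of $b_1$, so $b_1=0$. This proves (ii).

\medskip
\noindent\emph{Step 6. Proof of (iii).}
In this step every object is replaced by its conjugate, and we omit $\sigma$ from the notation. Thus $(u,w)$ has type $(1,\epsilon)$.

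Let $a$ be a K\"ahler class on $X$. Since $b_1(Y)=0$, after rescaling we can write
\[
a=h+\alpha+\beta,\qquad \alpha=N(I\otimes H),\qquad \beta\in H^{1,1}(Y,\R)^\Gamma,
\]
with $H$ Hermitian. The quotient $L_1$ of the pull-back of $E$ defines a map $A\times Y\to X$. It is an immersion, because its composite with $X\to B$ is \'etale, and it pulls $a$ back to $\alpha_1+\beta$. Hence $\beta$ is K\"ahler, and $\alpha_1$ and $\alpha_2=R'^*\alpha_1$ are positive definite. The second block of $\alpha_1$ in \eqref{blocks} gives
\begin{equation}\label{Hbig}
H>\epsilon I+\diag(u_1+w_1,u_2+w_2)\geq(1+\epsilon-2\epsilon^2)I>I.
\end{equation}
Since $|u_j-w_j|\leq1+2\epsilon^2<1+\epsilon$, the classes $\alpha_3$ and $\alpha_4$ are positive definite as well. By Lemma \ref{ansatz}, the class $\cA=h+\alpha+\beta$ on $\cX$ is K\"ahler on the central fibre. On the other fibres it equals $a$.

It remains to compute $\DF(\cX,\cA)$. We may pass to the \'etale cover $A\times Y$ of $B$. The intersection numbers depend only on Chern classes, so we may also replace $\mathcal E$ by the direct sum of its graded pieces. Thus we replace $\cX$ by $\mathcal V\times Y$, where
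\[
\mathcal V=\PP\bigl(L_1\oplus L_2\oplus(L_3\oplus L_4)\boxtimes\cO(1)\bigr)\to A\times\PP^1.
\]
Put $\cA_0=h+\alpha$ on $\mathcal V$. Expanding the powers of $\cA_0+\beta$, the terms which contain $K_Y$ cancel, and we find
\[
\DF(\mathcal V\times Y,\cA_0+\beta)=\binom nd\,\beta^d\,\DF(\mathcal V,\cA_0).
\]

We use the following form of the projective bundle formula. If $\gamma_1,\dots,\gamma_r$ are the Chern roots of a split bundle, each shifted by $\alpha$, then $(h+\alpha)^{r-1+k}$ pushes forward to their complete symmetric polynomial of degree $k$. This polynomial equals $\frac{(r-1+k)!}{k!}\int(\sum x_i\gamma_i)^k$, the integral being over the standard simplex with $r$ vertices.

We apply this to $V$, to $\mathcal V$, and to their four coordinate divisors, whose sums are $-K_V$ and $-K_{\mathcal V/\PP^1}$ respectively. Put $\tilde p=(\sum x_i\alpha_i)^4/4!$ and $t=x_3+x_4$. On $A\times\PP^1$ we have $(\sum x_i\gamma_i)^5=5!\,t\tilde p$. Writing $a_0=\cA_0|_V$, we get
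\begin{align*}
a_0^7&=7!\int_\Delta\tilde p\,dx, & c_1(V)\cdot a_0^6&=6!\int_{\partial\Delta}\tilde p\,d\nu,\\
\cA_0^8&=8!\int_\Delta t\tilde p\,dx, & K_{\mathcal V/\PP^1}\cdot\cA_0^7&=-7!\int_{\partial\Delta}t\tilde p\,d\nu.
\end{align*}
Consequently
\[
\DF(\mathcal V,\cA_0)=-7!\left(\int_{\partial\Delta}t\tilde p\,d\nu-\frac{\int_{\partial\Delta}\tilde p\,d\nu}{\int_\Delta\tilde p\,dx}\int_\Delta t\tilde p\,dx\right).
\]
Since $t=(1+z_0)/2$, formulas \eqref{volume} and \eqref{fut} show that this is a negative multiple of $\Phi(p_P)$, where $P=H^{-1}$. By \eqref{Hbig} we have $0<P<I$, so $\Phi(p_P)>0$ by Lemma \ref{sign}(a). Hence $\DF(\cX,\cA)<0$. This proves (iii), and with it Theorem \ref{tech}.
\end{proof}

The two main statements now follow quickly.

\begin{proof}[Proof of Theorems \ref{main} and \ref{mainK}]
Take $X$ as in Theorem \ref{tech}. It is defined over $\overline\Q$, hence over a number field. By (i) and (ii), Theorem \ref{LS} applies to $X_0$, so the fibres of $\cX\to\PP^1$ near $0$ admit cscK metrics. All fibres other than $X_0$ are isomorphic to $X$. Thus $X$ has a cscK metric, and it is K-semistable in the class of that metric by Theorem \ref{semistable}.

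By (iii) and Theorem \ref{semistable}, every K\"ahler class of $X^\sigma$ is K-unstable, has Mabuchi functional unbounded below, and contains no cscK metric. Finally $H^0(X^\sigma,T_{X^\sigma})=0$ by (i) and base change, so an extremal metric on $X^\sigma$ would have constant scalar curvature. Therefore there is none.
\end{proof}

\section{Revisiting the polarized theory}

Theorem \ref{main} does not conflict with the algebraic criteria of \cite{BJ25}, \cite{DZ25}. Conjugation preserves ampleness and intersection numbers. So by Theorem \ref{tech}(iii), the test configuration $\cX$ destabilizes every ample class of $X$ itself, and the cscK metrics of $X$ lie in transcendental classes.

The place where conjugation intervenes can be seen in a single intersection number. By \eqref{blocks}, for $\alpha=I\otimes H$ and $P=H^{-1}$ the number $-\ell(u)\cdot\ell(w)\cdot\alpha^2$ is a positive multiple of
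\[
P_1^2\,u_1w_1+P_2^2\,u_2w_2+|P_{12}|^2\,(u_1w_2+u_2w_1).
\]
The substitution \eqref{flip} preserves the first two terms and changes the sign of the third. The change cannot be absorbed into the off-diagonal entry of $P$, because $|P_{12}|^2\geq0$. This inequality comes from the real structure of $H^{1,1}$, which $\sigma$ does not respect.

We do not know the least dimension in which Theorem \ref{main} holds, nor whether it holds with $X$ simply connected.

\section{About the central fibre}

If holomorphic vector fields are allowed, then the classical Futaki invariant already separates two conjugate varieties.

\begin{Prop}
The manifold $X_0$ has a cscK metric. Its conjugate $X_0^\sigma$ has extremal metrics, but its Futaki invariant is nonzero in every K\"ahler class.
\end{Prop}

\begin{proof}
The first assertion is Theorem \ref{tech}(ii). For $H$ a large multiple of $I$, Lemmas \ref{ift} and \ref{ansatz}, with the K\"ahler--Einstein metric of $Y^\sigma$, give a metric on $X_0^\sigma$ whose scalar curvature is an affine function of $z_0$. This metric is extremal.

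The derivation of \eqref{Hbig} used only the quotient $L_1$, so it applies to every K\"ahler class of $X_0^\sigma$. By Lemma \ref{sign}(a) and \eqref{fut}, the Futaki invariant of $\xi$ is nonzero in each of these classes.
\end{proof}

\end{document}
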